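\documentclass{amsart}
\usepackage{geometry,amssymb}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\lk}{link}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\GL}{GL}

\title[Limit groups and virtual specialness]{Limit Groups over Partially Commutative Groups, Centraliser Extensions and Virtual Specialness}
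\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group is fully residually a given partially commutative (right-angled Artin) group $\GG$ if and only if it embeds in an iterated extension of centralisers of irreducible elements over $\GG$, and that all these extensions are virtually compact special. The embedding theorem was known for coherent $\GG$, and virtual specialness was an open question even in that case. It follows that a finitely generated group acting essentially freely and co-specially on a real cubing virtually embeds in a partially commutative group.

We also show that all $k$-generated subgroups of $d$-dimensional partially commutative groups embed in a single finitely generated partially commutative group, so that the bound on the width in this theory can be relaxed to a bound on the dimension. Examples show that neither this bound nor the passage to a finite index subgroup can be removed.
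\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about limit groups over free groups rests on two theorems. Kharlampovich and Miasnikov, \cite{KM98}, proved that they are the finitely generated subgroups of iterated centraliser extensions of free groups, a description with roots in Lyndon's parametric words, \cite{Lyn}. Wise, \cite{Wise}, proved that they are virtually special.

The goal of this paper is to prove both theorems for limit groups over an arbitrary partially commutative group $\GG$, that is, for finitely generated fully residually $\GG$ groups.

Casals-Ruiz and Kazachkov, \cite{CK15}, showed that limit groups over partially commutative groups are exactly the finitely generated groups acting essentially freely and co-specially on \emph{real cubings}, which are ultralimits of CAT(0) cube complexes of bounded width. Their main theorem identifies these groups with the finitely generated subgroups of \emph{graph towers}, which are built by attaching free, abelian and surface floors along centralisers. Casals-Ruiz, Duncan and Kazachkov, \cite{CDK}, later replaced graph towers by centraliser extensions when $\GG$ is coherent. Their argument uses the big powers property, which fails in every other partially commutative group. They also asked whether limit groups over coherent partially commutative groups are virtually special, \cite[Question 2]{CDK}.

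It was observed in \cite{CK15} that extending an arbitrary centraliser may destroy residual properties, already for $F_2\times F_2$. We therefore work with the following class.

\begin{defn*}[see Definition \ref{defn:ice}]
An \emph{iterated centraliser extension} over $\GG$ is the last term of a finite chain
$$
\GG=E_0<E_1<\dots<E_k,\qquad E_i=E_{i-1}\ast_{C_{E_{i-1}}(u_i)}\bigl(C_{E_{i-1}}(u_i)\times\langle s_i\rangle\bigr),
$$
where each $u_i\in E_{i-1}$ is irreducible.
\end{defn*}

Our first result says that no other floors are needed, whatever the group $\GG$.

\begin{thm*}[see Theorems \ref{thm:embed} and \ref{thm:special}]
Let $\GG$ be a finitely generated partially commutative group. A finitely generated group is fully residually $\GG$ if and only if it embeds in an iterated centraliser extension over $\GG$. Every such extension is virtually compact special.
\end{thm*}

Thus limit groups over $\GG$ virtually embed in partially commutative groups, and in particular are linear over $\BZ$. This answers the question of \cite{CDK}, in its form without compactness, for all $\GG$. In this generality compactness fails for the limit group itself, since it need not be finitely presented. We also deduce that, among finitely generated groups, virtually embedding in a partially commutative group is preserved by universal equivalence, see Corollary \ref{cor:univ}.

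The bound on the width enters \cite{CK15} because of Problem 1 of that paper, which asks for a finitely generated partially commutative group containing all $k$-generated subgroups of partially commutative groups. Minasyan, \cite{Min}, showed that none exists for $k\ge3$, by constructing $3$-generated subgroups of arbitrarily large cohomological dimension. We show that the dimension of the ambient groups is the only obstruction.

\begin{thm*}[see Theorem \ref{thm:dim}]
For all $k$ and $d$ there is $N(k,d)$ such that every $k$-generated subgroup of a partially commutative group of dimension at most $d$ embeds in a partially commutative group with at most $N(k,d)$ generators.
\end{thm*}

Together, these results give the following strengthening of the main theorem of \cite{CK15}.

\begin{thm*}[see Theorem \ref{thm:main}]
For a non-trivial finitely generated group $G$, the following are equivalent:
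\begin{enumerate}
\item $G$ acts essentially freely and co-specially on a real cubing;
\item for some $d$, the group $G$ is residually a partially commutative group of dimension at most $d$;
\item $G$ embeds in an iterated centraliser extension over a finitely generated partially commutative group.
\end{enumerate}
If they hold, then $G$ is a subgroup of a virtually compact special group, and a finite index subgroup of $G$ acts freely and co-specially on a cubing of finite width.
\end{thm*}

In (2), the target is allowed to depend on the element being separated. One would like to remove the bound $d$, and to conclude that $G$ itself embeds in a partially commutative group. Neither is possible. Without the bound, $G$ need not be linear. The group $\langle a,b,t\mid [t,a^2b^2]=1\rangle$, which is a limit group over a free group, embeds in no partially commutative group, and the index needed is unbounded even among groups of this form.

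Our proofs use neither graph towers nor the process of \cite{CK11}. They rely instead on the work of Weidmann and Reinfeldt, \cite{WR}, and of Guirardel and Levitt, \cite{GL}. Unlike the construction of graph towers, they are not effective.

\subsection*{Organization of the paper}
In Section \ref{sec:pc}, we prove a big powers lemma for irreducible elements. In Section \ref{sec:ice}, we study iterated centraliser extensions and show that groups of parametric words embed in them. In Section \ref{sec:lift}, we lift equations over $\GG$ to equations over a virtually free group $V$.

The map $V\to\GG$ has a large kernel, so an embedding theorem over $V$ would say nothing about $\GG$. In Section \ref{sec:param}, we prove something finer: solution sets over $V$ contain parametric families which are dense in the Zariski topology of a \emph{linear representation of $\GG$}. The embedding theorem and virtual specialness follow in Section \ref{sec:embed}. Section \ref{sec:dim} treats groups of bounded dimension, and Section \ref{sec:main} contains the main theorem and the examples.

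\section{Partially commutative groups}\label{sec:pc}

In this section we fix notation and recall standard facts, see \cite{Ser, DKR, HsW, HW}.

Let $\Gamma$ be a finite simplicial graph with vertex set $A$ and complement $\Delta$, and let $\GG=\GG(\Gamma)$ be generated by $A$, with adjacent vertices commuting. The \emph{dimension} of $\GG$ is the largest size of a clique of $\Gamma$. The group $\GG$ is linear over $\BZ$ and has unique roots. Linear groups are equationally Noetherian: every system of equations is equivalent to a finite subsystem, \cite{BMR}.

A \emph{parabolic} subgroup is a conjugate of $\langle B\rangle$, $B\subseteq A$. It is a retract of $\GG$, hence closed under taking roots. Every $S\subseteq\GG$ lies in a smallest parabolic subgroup $\Pc(S)$, and intersections of parabolic subgroups are parabolic. The subgroup $\Pc(S)$ is conjugate to $\langle B\rangle$ for a unique set $B=\supp(S)$. If $P\le Q$ are parabolic, then $P$ is parabolic in $Q$, and $P=Q$ if their supports agree.

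Let $g\ne1$ and let $B_1,\dots,B_r$ be the connected components of $\supp(g)$ in $\Delta$. Then $\Pc(g)=P_1\times\dots\times P_r$ with $\supp(P_j)=B_j$. The projections $g_j\in P_j$ of $g$ have support $B_j$ and are called the \emph{components} of $g$. If $r=1$, then $g$ is \emph{irreducible}. The centraliser of $g$ is
\begin{equation}\label{eq:cent}
C(g)=P_0\times\langle\sqrt{g_1}\rangle\times\dots\times\langle\sqrt{g_r}\rangle,
\end{equation}
where $\sqrt{g_j}$ is the maximal root of $g_j$ and $P_0$ is a parabolic subgroup which commutes with $\Pc(g)$ and has support disjoint from $\supp(g)$.

Order the letters of a reduced word by the transitive closure of the following relation: $p<p'$ if $p$ comes before $p'$ and their generators are equal or non-adjacent. The reduced words representing the same element are the linear extensions of this order.

Let $\widetilde X$ be the universal cover of the standard cube complex of $\GG$. Its hyperplanes are oriented and labelled by $A$, and crossing hyperplanes have adjacent labels. The letters of a reduced word for $g$ correspond to the hyperplanes separating $1$ from $g$, and the above order is the nesting order. The stabiliser of a hyperplane labelled $v$ is conjugate to $\langle\lk(v)\rangle$. These hyperplanes are the edges of a tree $T_v$, whose vertex stabilisers are the conjugates of $\langle A\setminus\{v\}\rangle$. We write $|g|_v$ for the number of them separating $1$ from $g$. One has $v\in\supp(S)$ if and only if $\langle S\rangle$ fixes no vertex of $T_v$. By Serre's lemma, for finite $S$,
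\begin{equation}\label{eq:serre}
\supp(S)=\bigcup_{g,g'\in S}\bigl(\supp(g)\cup\supp(gg')\bigr).
\end{equation}

\begin{lem}\label{lem:overlap}
Let $u$ be irreducible, let $v\in\supp(u)$ and let $\gamma$ be the axis of $u$ in $T_v$. There is $R$ such that:
\begin{enumerate}
\item if the axis of an element $h$ shares a segment of length $R$ with $\gamma$, then $u\in\Pc(h)$;
\item if $g\gamma$ shares a segment of length $R$ with $\gamma$, then $g\in C(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $u$ is cyclically reduced. The word $\cdots uuu\cdots$ labels a geodesic line in $\widetilde X$, and the edges of $\gamma$ are the hyperplanes labelled $v$ which it crosses. Since $\supp(u)$ is connected in $\Delta$,
\begin{equation}\label{eq:far}
\text{two letters with $|A|$ full copies of $u$ between them are comparable.}
\end{equation}
Hence, if $\h,\h'$ are sufficiently distant edges of $\gamma$, then all hyperplanes of some copy of $u$ separate $\h$ from $\h'$.

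Attach the element $gag^{-1}$ to the hyperplane dual to the edge $(g,ga)$. It is independent of the edge and commutes with the stabiliser of the hyperplane. The elements attached to one copy of $u$, taken in reverse order and with the signs of the letters, have product $u$.

Let $\Pc(h)=x\langle B\rangle x^{-1}$. This group contains the element attached to any hyperplane meeting the subcomplex spanned by $x\langle B\rangle$. Every edge of the axis of $h$ is such a hyperplane. If $\h$ and $\h'$ meet the subcomplex, then so does every hyperplane separating them, and (1) follows.

An element stabilising $\h$ and $\h'$ permutes the finitely many hyperplanes which separate them. Their stabilisers are closed under roots, so it stabilises each of them and commutes with $u$. Now suppose that $\gamma\cap g\gamma$ is long. For a suitable sign, $u^{-1}gu^{\pm1}g^{-1}$ fixes a long segment of $\gamma$, so $gug^{-1}\in C(u)$. Comparing supports and translation lengths in (\ref{eq:cent}) gives $gug^{-1}=u^{\pm1}$. Thus $g^2\in C(u)$, and $g\in C(u)$ by uniqueness of roots.
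\end{proof}

\begin{lem}\label{lem:bp}
Let $u$ be irreducible, $v\in\supp(u)$ and $D\ge0$. There is $n_0$ with the following property. Let
$$
h=u^{n_1}g_1\cdots u^{n_m}g_m,\qquad m\ge1,\quad |n_i|\ge n_0,\quad g_i\notin C(u),\quad |g_i|_v\le D,
$$
and put $p_j=g_1\cdots g_j$, $p_0=1$ and $w_j=p_jup_j^{-1}$. Then $\Pc(h)=\Pc(w_0,\dots,w_{m-1},p_m)$. In particular, $h\ne1$.
\end{lem}
\begin{proof}
Put $h_j=u^{n_1}g_1\cdots u^{n_j}g_j$ and $\gamma_j=h_j\gamma$, and extend this sequence of lines by $\gamma_{j+m}=h\gamma_j$. By Lemma \ref{lem:overlap}(2), the projections of the lines $g_i^{\pm1}\gamma$ to $\gamma$ lie in a bounded segment depending only on $u$, $v$ and $D$. So, for large $n_0$, the projections of $\gamma_{j-1}$ and $\gamma_{j+1}$ to $\gamma_j$ are separated by a segment $\sigma_j$ of length at least $R$. The path which runs through the $\sigma_j$, joining consecutive ones by geodesics, has no backtracking. It is therefore the axis of $h$.

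By Lemma \ref{lem:overlap}(1), $\Pc(h)$ contains every $h_juh_j^{-1}$. Since $h_j=w_0^{n_1}\cdots w_{j-1}^{n_j}p_j$, it contains, inductively, every $w_j$ and also $p_m$. The same formula for $j=m$ gives the opposite inclusion.
\end{proof}

For a group $E$ and $u\in E$, write $E(u)=E\ast_{C_E(u)}(C_E(u)\times\langle s\rangle)$. By permuting cyclically, commuting $s$ with elements of $C_E(u)$ and multiplying adjacent factors, any element of $E(u)$ is conjugated to one of the forms
\begin{itemize}
\item[(a)] $g\in E$;
\item[(b)] $s^ec$, where $e\ne0$ and $c\in C_E(u)$;
\item[(c)] $s^{e_1}g_1\cdots s^{e_m}g_m$, where $m\ge1$, $e_i\ne0$ and $g_i\in E\setminus C_E(u)$.
\end{itemize}

\begin{lem}\label{lem:indep}
Let $u_1,\dots,u_r$ be the components of an element of $\GG$ and let $w\in\GG\ast F(y_1,\dots,y_r)$. If $w(u_1^n,\dots,u_r^n)=1$ for all large $n$, then $w(u_1^{n_1},\dots,u_r^{n_r})=1$ for all integers $n_1,\dots,n_r$.
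\end{lem}
\begin{proof}
Fix $v\in\supp(u_1)$. For $j\ge2$, the element $u_j$ is elliptic in $T_v$, so $|u_j^n|_v$ is bounded. Hence $w_n=w(s,u_2^n,\dots,u_r^n)\in\GG(u_1)$ is conjugate to a form (a), (b) or (c) whose coefficients have $|\cdot|_v$ bounded independently of $n$. For large $n$, the substitution $s=u_1^n$ cannot kill the form (b), since $|u_1^{en}|_v\to\infty$, nor the form (c), by Lemma \ref{lem:bp}. So $w_n=1$ for all large $n$. Substitute $s=u_1^{n_1}$ and use induction on $r$.
\end{proof}

\section{Iterated centraliser extensions}\label{sec:ice}

We say that a property holds for \emph{generic} $\n\in\BZ^k$ if it holds for all large $n_1$, for all $n_2$ large in terms of $n_1$, and so on. Finitely many generic properties hold simultaneously for generic $\n$.

\begin{defn}\label{defn:ice}
Let $E_0=\GG$ and $E_i=E_{i-1}(u_i)$, with new generator $s_i$, for $i=1,\dots,k$. For $\n\in\BZ^k$, the \emph{specialisation} $\spe_\n:E_k\to\GG$ is the retraction defined recursively by $\spe_\n(s_i)=\spe_\n(u_i)^{n_i}$. An element is \emph{irreducible} if its specialisation is irreducible for generic $\n$. We call $E_k$ an \emph{iterated centraliser extension} over $\GG$ if all the $u_i$ are irreducible.
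\end{defn}

We write $\bar g$ for $\spe_\n(g)$. The case of a single extension in the last assertion below appears in \cite{CK11,CK15}.

\begin{prop}\label{prop:comp}
Let $E$ be an iterated centraliser extension over $\GG$ and let $1\ne g\in E$. There are a non-empty set $B\subseteq A$, with connected components $B_1,\dots,B_r$, and a factorisation $g=g_1\cdots g_r$ in $E$, such that, for generic $\n$, we have $\supp(\bar g)=B$ and $\bar g_j$ is the component of $\bar g$ with support $B_j$. In particular, $E$ is discriminated by its retractions onto $\GG$.
\end{prop}
\begin{proof}
We use induction on $k$. Let $E=E_{k-1}(u)$. The statement is invariant under conjugation, so we may assume that $g$ has the form (b) or (c). Let $g^0\in E_{k-1}$ be the image of $g$ under $s\mapsto1$. Put $S=\{u,c\}$ in case (b). In case (c), put $S=\{w_0,\dots,w_{m-1},g^0\}$, with $w_j$ defined as in Lemma \ref{lem:bp}.

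For generic $(n_1,\dots,n_{k-1})$, the element $\bar u$ is irreducible and, by induction, the coefficients in (c) specialise to elements not commuting with $\bar u$. For large $n_k$ we then have $\Pc(\bar g)=\Pc(\bar S)$, by (\ref{eq:cent}) in case (b) and by Lemma \ref{lem:bp} in case (c). Moreover, $\bar g(\bar g^0)^{-1}$ is a product of powers of conjugates of $\bar u$ lying in $\bar S$.

By (\ref{eq:serre}) and induction, $\supp(\bar S)$ is generically a fixed set $B$, and it contains the generic support of $\bar u$. Let $B_1$ be the component of $B$ containing the latter, and write $\Pc(\bar g)=P_1\times\dots\times P_r$. A conjugate of $\bar u$ in this product lies in $P_1$. So, for $j\ge2$, the elements $\bar g$ and $\bar g^0$ have the same projection to $P_j$, and this projection is the component of $\bar g^0$ with support $B_j$. By induction, it is generically the specialisation of a fixed element $g_j\in E_{k-1}$. Put $g_1=g(g_2\cdots g_r)^{-1}$.
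\end{proof}

The $g_j$ are irreducible. They commute, since they do so generically. We call them the \emph{components} of $g$.

\begin{defn}
A \emph{parametric group} over a group $H$ is a group $\Pi_k$ of functions $\BZ^k\to H$ obtained as follows. The group $\Pi_0=H$ consists of the constants, and $\Pi_i$ is generated by $\Pi_{i-1}$ and one function
$$
(t_1,\dots,t_i)\mapsto z_i(t_1,\dots,t_{i-1})^{t_i},\qquad z_i\in\Pi_{i-1}.
$$
A \emph{parametric family} in $H^m$ is an $m$-tuple of elements of a parametric group.
\end{defn}

\begin{prop}\label{prop:par}
Every parametric group over $\GG$ embeds in an iterated centraliser extension over $\GG$, by a homomorphism which is the identity on $\GG$.
\end{prop}
\begin{proof}
We construct, by induction on $k$, a homomorphism $\iota:\Pi_k\to E$ such that evaluation at any point of $\BZ^k$ has the form $\spe_\n\circ\iota$. Such a homomorphism is injective.

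Suppose that $\iota:\Pi_{k-1}\to E$ is given, and put $z=z_k$ and $u=\iota(z)$. We may assume that $u\ne1$. Let $u_1,\dots,u_r$ be its components, and obtain $E'$ from $E$ by extending their centralisers in turn, with new generators $s_1,\dots,s_r$. We send $z^{t_k}$ to $s_1\cdots s_r$.

To see that this defines a homomorphism, let $w\in\Pi_{k-1}\ast\langle y\rangle$ satisfy $w(z^{t_k})=1$, and let $w'$ be obtained by applying $\iota$ to its coefficients. For every integer $n$ we have $w(z^n)=1$ in $\Pi_{k-1}$, so $w'(u^n)=1$ in $E$. By Lemma \ref{lem:indep}, a generic specialisation of $E$ kills $w'(u_1^{n_1}\cdots u_r^{n_r})$ for all $n_1,\dots,n_r$. Thus a generic specialisation of $E'$ kills $w'(s_1\cdots s_r)$, and this element is trivial by Proposition \ref{prop:comp}. Finally, giving all $r$ new parameters the value $t$ sends $s_1\cdots s_r$ to $\bar u^t$, which gives the required description of the evaluations.
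\end{proof}

\section{Lifting equations to a virtually free group}\label{sec:lift}

In this section we remove the commutation relations of $\GG$. The first step, and in particular the map $\sigma$ below, is due to Diekert and Muscholl, \cite{DM}; see also \cite{CK11}. We give a proof in the form that we need.

Fix $a\in A$. Let $\GG'=\langle A\setminus\{a\}\rangle\ast\langle a\rangle$ and let $\pi:\GG'\to\GG$ be the natural map. A \emph{relator} is a conjugate in $\GG'$ of a commutator $[f,h]$, where $f\in\langle B\rangle$, $h\in\langle B'\rangle$ and every vertex of $B$ is adjacent in $\Gamma$ to every vertex of $B'$. Relators lie in $\ker\pi$.

\begin{lem}\label{lem:section}
There is a set-theoretic section $\sigma$ of $\pi$ which fixes each generator, maps $\langle B\rangle$ into $\langle B\rangle$ for each $B\subseteq A$, and is such that $\sigma(x)\sigma(y)\sigma(xy)^{-1}$ is always a product of $6(|A|+1)^2$ relators.
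\end{lem}
\begin{proof}
Let $c_1<\dots<c_m$ be the letters $a^{\pm1}$ of a reduced word for $g$. For any other letter $p$, let $s(p)$ and $r(p)$ be the numbers of $c_i$ below and above $p$. A \emph{level function} is an order-preserving integer function $\lambda$ on these other letters with $s(p)\le\lambda(p)\le m-r(p)$. It determines a lift
$$
[\lambda]=g_0c_1g_1\cdots c_mg_m\in\GG'
$$
of $g$, where $g_j$ is the product of the letters of level $j$ in any order compatible with $<$.

\emph{Claim. If $(\lambda(p),\lambda'(p))$ takes at most $n$ values off the diagonal, then $[\lambda]$ and $[\lambda']$ differ by a product of $n$ relators.}

Passing through $\min(\lambda,\lambda')$, we may assume that $\lambda\le\lambda'$. Let $(i,j)$ be the lexicographically least off-diagonal value and let $C$ be the set of letters where it is attained. By minimality, a letter outside $C$ which is below a letter of $C$ has $\lambda'=\lambda\le i$. So lowering $\lambda'$ to $i$ on $C$ gives a level function $\lambda''\ge\lambda$. The lifts $[\lambda']$ and $[\lambda'']$ are spelled by linear extensions $w_1hfw_2$ and $w_1fhw_2$, where $f$ consists of the letters of $C$. Each letter of $f$ is therefore incomparable with each letter of $h$, and the two lifts differ by one relator. The claim follows by induction on $n$.

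Let $\lambda_g(p)$ be $s(p)$ plus the number of positive letters $c_i$ incomparable with $p$. Every $c_i$ counted for $p$ is also counted for any $p'>p$, so $\lambda_g$ is a level function. Put $\sigma(g)=[\lambda_g]$. Inverting $g$ replaces $\lambda_g$ by $m-\lambda_g$, so $\sigma(g^{-1})=\sigma(g)^{-1}$.

Suppose that the product $g=xy$ is reduced and that $c_1,\dots,c_k$ belong to $x$. Then $\sigma(x)\sigma(y)=[\lambda']$, where $\lambda'=\lambda_x$ on $x$ and $\lambda'=k+\lambda_y$ on $y$. On each of $x$ and $y$, both $\lambda'(p)$ and $\lambda_g(p)$ are determined by $(s(p),r(p))$. They can differ only if $p$ is in $x$ and incomparable with $c_{k+1}$, or is in $y$ and incomparable with $c_k$.

We show that $s(p)$ takes at most $|A|+1$ values on the letters $p$ incomparable with a given $c=c_l$. Let $D$ be the set of letters $\le c$, and let $m_b$ be the largest letter $b^{\pm1}$ in $D$. If $c_i<p$, then $c_i\in D$ and $p\notin D$. Join $c_i$ to $p$ by a chain in which consecutive generators are equal or non-adjacent, and let $p'<p''$ be the step at which it leaves $D$. If $b$ is the generator of $p'$, then $m_b$ is comparable with $p''$, so $c_i\le m_b<p$. Hence $s(p)$ is either $0$ or the number of $c_i\le m_b$ for some $b$. The same argument applies to $r(p)$.

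By the claim, $\sigma(x)\sigma(y)$ and $\sigma(xy)$ differ by $2(|A|+1)^2$ relators. For arbitrary $x$ and $y$, write $x=x'z$, $y=z^{-1}y'$ and $xy=x'y'$, with all three products reduced, and apply this three times.
\end{proof}

The lemma leads to equations over a free group with constraints of the form $y\in F(B)$. We now express these constraints by commutation with elements of finite order. Virtually free groups are used in a related way, for twisted equations, by Dahmani and Guirardel, \cite{DG}.

For $a\in A$, let $K_a=\langle\theta_a,\theta_a'\rangle\cong(\BZ/3)^2$, and put $K=\prod_aK_a$ and
$$
V=\langle K,A\mid a\theta_aa^{-1}=\theta_a',\ \ [a,K_b]=1\text{ for }b\ne a\rangle.
$$
This is a multiple HNN extension of $K$. So $V$ is virtually free, contains $F(A)$, and its finite subgroups are conjugate into $K$. Killing $K$ defines epimorphisms $\kappa:V\to F(A)$ and $q:V\to\GG$.

\begin{lem}\label{lem:V}\
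\begin{enumerate}
\item If $x\in V$ centralises $K_b$, then $\kappa(x)\in F(A\setminus\{b\})$.
\item If $x\theta_ax^{-1}=\theta_a'$, then $a$ has exponent sum $1$ in $x$.
\item Every finite subgroup of $V$ is a retract of its normaliser.
\item Every virtually abelian subgroup of $V$ is abelian.
\end{enumerate}
\end{lem}
\begin{proof}
View $V$ as an HNN extension of $V_b=\langle K,A\setminus\{b\}\rangle$ with stable letter $b$. The group $K_b$ is central in $V_b$ and lies in neither associated subgroup. So it fixes a unique vertex of the Bass--Serre tree, and its centraliser lies in $V_b$. This proves (1).

Let $\omega_a:V\to(\BZ/3)\wr\BZ$ send $a$ to the shift, send $\theta_a$ and $\theta_a'$ to the basis vectors at $0$ and $1$, and kill the other generators. Applying $\omega_a$ gives (2). The product of the $\omega_a$ is injective on finite subgroups. If $N$ is finite and $\omega_a(N)\ne1$, then $\omega_a$ maps the normaliser of $N$ into the base of the wreath product. Hence the normaliser maps to a vector space over $\BZ/3$, injectively on $N$, and (3) follows.

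An infinite virtually abelian subgroup of $V$ is virtually cyclic without involutions, so it is $N\rtimes\BZ$ with $N$ finite. By (3) it is $N\times\BZ$, and $N$ is abelian.
\end{proof}

\begin{prop}\label{prop:lift}
Let $X\subseteq\GG^m$ be the solution set of a finite system of equations with coefficients in $\GG$. There are finitely many systems over $V$, with coefficients in $K$, such that $X$ is the union of the images of their solution sets under the map which applies $q$ to the first $m$ coordinates.
\end{prop}
\begin{proof}
Consider finite systems over $\GG$ together with constraints $y_j\in\langle B_j\rangle$. After adding variables, all equations have the form $y_i=b$ with $b\in A$, or $y_iy_j=y_l$. Lift the system to $\GG'$ as follows. Keep the constraints and the equations $y_i=b$. Replace $y_iy_j=y_l$ by
$$
y_iy_jy_l^{-1}=\prod_{\nu=1}^{6(|A|+1)^2}z_\nu[f_\nu,h_\nu]z_\nu^{-1},\qquad f_\nu\in\langle B_\nu\rangle,\quad h_\nu\in\langle B'_\nu\rangle,
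$$
in new variables, where $(B_\nu,B'_\nu)$ is a pair as in the definition of a relator. There are finitely many choices of these pairs. Solutions of the lifted systems project to solutions of the original one, and by Lemma \ref{lem:section} every solution arises in this way.

Doing this for each $a\in A$ in turn gives constrained systems over $F(A)$. In each of them, replace the constraint $y_j\in F(B_j)$ by the equations $[y_j,K_b]=1$, $b\notin B_j$. Replace the coefficient $a$ by a variable $x_a$ subject to $x_a\theta_ax_a^{-1}=\theta_a'$ and $[x_a,K_b]=1$, $b\ne a$. A solution in $F(A)$, with $x_a=a$, is a solution in $V$. Conversely, by Lemma \ref{lem:V}, $\kappa$ maps solutions in $V$ to solutions in $F(A)$ with $x_a=a$.
\end{proof}

\section{Parametric families of solutions}\label{sec:param}

Fix an embedding $\GG\le\GL_\ell(\BZ)$ whose image is congruent to $I$ modulo $3$. One is obtained from any faithful integral representation by precomposing with the injective endomorphism $a\mapsto a^e$, for suitable $e$. We use the Zariski topology of $\GL_\ell(\mathbb Q_3)^m$, in which word maps are continuous. For a parametric family $f$ in $V^m$, let $\cl(f)$ be the closure of the image of $q\circ f$.

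\begin{lem}\label{lem:irr}
The set $\cl(f)$ is irreducible.
\end{lem}
\begin{proof}
Let $R_k$ be the ring of power series in $t_1,\dots,t_k$ over the $3$-adic integers whose coefficients tend to zero. It is a domain, and its elements are determined by their values on $\BZ^k$. The matrices over $R_k$ congruent to $I$ modulo $3$ form a group. If $M$ is one of them, then
$$
M^{t_{k+1}}=\sum_{j\ge0}\binom{t_{k+1}}{j}(M-I)^j
$$
is such a matrix over $R_{k+1}$, because $3^j/j!$ tends to zero and is divisible by $3$ for $j\ge1$. So the entries of $q\circ f$ lie in some $R_k$. If a product of two polynomials vanishes on $q\circ f$, then one of them does.
\end{proof}

Call $X\subseteq V^m$ \emph{parametrisable} if there are finitely many parametric families $f_j$ with values in $X$ such that $q(X)\subseteq\bigcup_j\cl(f_j)$. This property is preserved by finite unions, finite products and images under word maps.

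A \emph{move} on $Y\subseteq V^m$ is a family of maps $\mu_t:Y\to Y$, $t\in\BZ$, with $\mu_0$ the identity, of the form $\mu_t(y)=w(y,z(y)^t)$. Here $z$ is a word and $w$ is a tuple of words, with coefficients in $V$. The next lemma imitates the classical proof that a group generated by connected algebraic subgroups is closed.

\begin{lem}\label{lem:dense}
Let $X\subseteq Y\subseteq V^m$ with $X$ parametrisable. If every point of $Y$ is obtained from a point of $X$ by finitely many maps $\mu_t$ belonging to moves on $Y$, then $Y$ is parametrisable.
\end{lem}
\begin{proof}
Applying a move with a new parameter to a parametric family $f$ in $Y$ gives a parametric family $\mu f$ in $Y$ with $\cl(\mu f)\supseteq\cl(f)$. Let $f_j$ be the families for $X$. Among the families obtained from $f_j$ by finitely many moves, choose $f_j'$ with $\cl(f_j')$ of maximal dimension. By Lemma \ref{lem:irr}, $\cl(\mu f_j')=\cl(f_j')$ for every move. By continuity, $\cl(f_j')$ is invariant under the word maps induced by all the $\mu_t$. So $\bigcup_j\cl(f_j')$, which contains $q(X)$, contains $q(Y)$.
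\end{proof}

In particular, every coset of a subgroup $C\le V$ is parametrisable: use the moves $y\mapsto yc^t$, $c\in C$.

Our other moves come from twists. Let $L$ be the fundamental group of a graph of groups, let $e$ be an edge, and let $z$ be an element of the group at the origin of $e$ which centralises the edge group. The \emph{twist} $\beta$ is the automorphism induced on loops by $e\mapsto ze$. Its outer class is independent of the base vertex, and it is the identity on the base vertex group. There is $\hat z\in L$ such that, for each $g\in L$,
\begin{equation}\label{eq:twist}
\beta^t(g)=g_0\hat z^{\pm t}g_1\cdots\hat z^{\pm t}g_l\quad\text{for all }t\in\BZ,
\end{equation}
with $g_i\in L$ and the signs independent of $t$. A twist of a vertex group, in a splitting for which the incident edge groups are elliptic, extends to a twist of $L$ by refining the graph of groups.

We use two known theorems. The first is the existence of factor sets, which form the first level of the Makanin--Razborov diagram over a hyperbolic group with torsion. We state it for $V$, in which no one-ended group embeds.

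\begin{thm}[Weidmann--Reinfeldt, \cite{WR}]\label{thm:WR}
Let $M$ be a finitely generated one-ended fully residually $V$ group. There is a finite set $\Sigma\subseteq M\setminus\{1\}$ such that, for every homomorphism $\varphi:M\to V$, there is $\alpha\in\Aut(M)$ for which $\varphi\circ\alpha$ kills an element of $\Sigma$.
\end{thm}

\begin{thm}[{Guirardel--Levitt, \cite[Section 4]{GL}}]\label{thm:GL}
Let $M$ be one-ended and hyperbolic relative to a finite family $\mathcal P$ of infinite finitely generated proper subgroups. There are a splitting of $M$, and a finite index subgroup $\Out^0$ of the group of outer automorphisms preserving the conjugacy classes in $\mathcal P$, such that restriction to vertex groups gives an exact sequence
$$
1\to\mathcal T\to\Out^0\to\prod\nolimits_xO_x\to1.
$$
The group $\mathcal T$ is generated by twists, and the product is over vertices $x$ of two kinds.
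\begin{enumerate}
\item The group $M_x$ is conjugate to a member of $\mathcal P$, and $O_x$ consists of its outer automorphisms which act on each incident edge group as a conjugation.
\item The quotient of $M_x$ by a finite normal subgroup $N$ is the fundamental group of a compact hyperbolic $2$-orbifold $O$, and incident edge groups map into finite or boundary subgroups. The group $O_x$ maps with finite kernel onto a finite index subgroup of the mapping class group of $O$.
\end{enumerate}
\end{thm}

The choice of $V$ ensures that torsion causes no difficulty in the next statement.

\begin{prop}\label{prop:twists}
Let $M$ be a finitely generated one-ended fully residually $V$ group. Then twists and inner automorphisms generate a finite index subgroup of $\Aut(M)$.
\end{prop}
\begin{proof}
Let $V^0$ be a free normal subgroup of finite index in $V$. The intersection of the kernels of all homomorphisms $M\to V/V^0$ has finite index in $M$ and is a limit group over a free group. It is hyperbolic relative to abelian subgroups, \cite{Dah}. By \cite{Dru}, $M$ is hyperbolic relative to finitely generated virtually abelian subgroups, and these are abelian by Lemma \ref{lem:V}(4). After discarding the virtually cyclic ones, they represent the conjugacy classes of maximal abelian subgroups of rank at least two. So, unless $M$ is abelian, Theorem \ref{thm:GL} applies and $\Out^0$ has finite index in $\Out(M)$.

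It suffices to find, for each $x$, twists of $M_x$ in splittings relative to the incident edge groups which generate a subgroup commensurable with $O_x$. Indeed, their extensions to $M$ act by conjugation on the other vertex groups.

Suppose that $M_x$ is abelian; this also covers the case of abelian $M$. Write $M_x=J\times\langle e_1,\dots,e_n\rangle$, where the second factor is free abelian and $J$ consists of the elements with a non-zero power in the subgroup generated by the incident edge groups. The automorphisms fixing $J$ pointwise have finite index in $O_x$. A subgroup of index at most two of them is generated by the maps $e_i\mapsto ze_i$, with $z\in J\times\langle e_j:j\ne i\rangle$. These are twists in HNN splittings.

In the second case, apply Lemma \ref{lem:V}(3) through a homomorphism $M\to V$ which is injective on $N$. We find that $N$ is an abelian retract of $M_x$, so $M_x=N\times\pi_1(O)$. Since $M$ has no involutions, $O$ has no mirrors. Every Dehn twist about a two-sided simple closed curve $c$ therefore lifts to a twist of $M_x$ over $N\times\langle c\rangle$.

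Finally, Dehn twists generate a finite index subgroup of the mapping class group of any compact surface with marked points. For closed surfaces without marked points this is due to Dehn and Lickorish, see \cite{FM,Lick}. The general case follows from the Birman exact sequence. Indeed, pushing a point along a two-sided simple loop, or twice along a one-sided one, is a product of Dehn twists, and these loops and squares generate a subgroup of index at most two of the fundamental group.
\end{proof}

\begin{thm}\label{thm:param}
The solution set in $V^m$ of any system of equations with coefficients in $K$ is parametrisable.
\end{thm}
\begin{proof}
Since $V$ is linear, such sets satisfy the descending chain condition. Let $X$ be a minimal counterexample, and let $L$ be the quotient of $K\ast F(y_1,\dots,y_m)$ by the words which vanish on $X$. Then $X$ is the set of homomorphisms $L\to V$ which are the identity on $K$. For $1\ne g\in L$, the set $X_g$ of those killing $g$ is a smaller solution set, and so is parametrisable. Hence $X$ is not a finite union of sets $X_g$, which means that $L$ is fully residually $V$.

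Finite subgroups of $L$ have order at most $|K|$. By \cite{Lin}, $L$ is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finite or finitely generated and one-ended.

\emph{Case 1: some vertex group $M$ is one-ended.} Every twist of $M$ extends to a twist of $L$, because finite groups are elliptic in any splitting. Choosing a base vertex whose group contains $K$, we represent its outer class by a twist $\beta$ which is the identity on $K$. By (\ref{eq:twist}), $\varphi\mapsto\varphi\circ\beta^t$ is a move on $X$. Let $\mathcal B\le\Aut(L)$ be generated by all these $\beta$.

Let $\Sigma$ be given by Theorem \ref{thm:WR}. By Proposition \ref{prop:twists}, there are $\alpha_1,\dots,\alpha_n\in\Aut(M)$ such that every automorphism of $M$ is $\delta\circ\alpha_i$, where $\delta$ is a product of twists and inner automorphisms. Up to conjugation in $L$, $\delta$ is the restriction of an element of $\mathcal B$. So, for each $\varphi\in X$, there is $\beta\in\mathcal B$ such that $\varphi\circ\beta$ lies in the parametrisable set
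$$
\bigcup_{i=1}^n\bigcup_{g\in\Sigma}X_{\alpha_i(g)}.
$$
By Lemma \ref{lem:dense}, $X$ is parametrisable, a contradiction.

\emph{Case 2: all vertex groups are finite.} We may take the base vertex group to be $K$. Choose a homomorphism $\iota_x:L_x\to K$ for each vertex $x$, equal to the identity at the base vertex. For each edge $e$, choose $d_e\in V$ conjugating one of the two resulting maps on the edge group to the other. These data define an element of $X$, by applying the $\iota_x$ to the group elements in a loop and replacing each $e$ by $d_e$. Every element of $X$ arises in this way, because finite subgroups of $V$ are conjugate into $K$.

There are finitely many choices of the $\iota_x$. For each choice, $d_e$ ranges over the empty set or a coset of a centraliser. Thus $X$ is a finite union of images of products of cosets under word maps. So it is parametrisable, again a contradiction.
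\end{proof}

\section{The embedding theorem and virtual specialness}\label{sec:embed}

\begin{thm}\label{thm:embed}
Let $G$ be a finitely generated group. Then $G$ is fully residually $\GG$ if and only if it embeds in an iterated centraliser extension over $\GG$. It is residually $\GG$ if and only if it embeds in a finite direct product of such extensions.

If $G$ contains $\GG$, the same holds with all homomorphisms to $\GG$ and to the extensions required to be the identity on $\GG$.
\end{thm}
\begin{proof}
The conditions are sufficient by Proposition \ref{prop:comp}. Conversely, the set $X\subseteq\GG^m$ of homomorphisms $G\to\GG$ under consideration is the solution set of a finite system. By Proposition \ref{prop:lift} and Theorem \ref{thm:param}, there are parametric families $f_1,\dots,f_r$ over $\GG$, with values in $X$, whose Zariski closures cover $X$. Each $f_j$ defines a homomorphism from $G$ to a parametric group. By Proposition \ref{prop:par}, we obtain a homomorphism $\Phi_j$ from $G$ to an iterated centraliser extension, with the same kernel.

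If $\Phi_j(g)=1$, then the word $g$ vanishes on the closure of the image of $f_j$. So every $\varphi\in X$ kills $\ker\Phi_j$ for some $j$. If $G$ is residually $\GG$, then $\bigcap_j\ker\Phi_j=1$. If no $\Phi_j$ is injective, choose $1\ne g_j\in\ker\Phi_j$. Then every $\varphi\in X$ kills one of $g_1,\dots,g_r$, and $G$ is not fully residually $\GG$.
\end{proof}

Recall from \cite{HW} that a compact cube complex is special if and only if it admits a local isometry to the standard complex of a partially commutative group. One may use the group with a generator for each hyperplane, in which crossing hyperplanes commute. We need the following result of Shepherd, \cite[Corollary 4.8]{She}.

\begin{thm}\label{thm:She}
Let $Z_1,\dots,Z_p\to Y$ be local isometries of compact special cube complexes. There is a finite special cover $\widehat Y\to Y$ in which every elevation $\widehat Z$ of every $Z_j$ is embedded and does not inter-osculate with hyperplanes. That is, an edge with an endpoint in $\widehat Z$ lies in $\widehat Z$ whenever its dual hyperplane meets $\widehat Z$.
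\end{thm}

\begin{thm}\label{thm:special}
If $E$ is virtually compact special and has unique roots, then $E(u)$ is virtually compact special for every $u\in E$. In particular, every iterated centraliser extension over $\GG$ is virtually compact special.
\end{thm}
\begin{proof}
The second assertion follows from the first by induction, since residually $\GG$ groups have unique roots.

Let $E^0=\pi_1(Y)$ be normal of finite index in $E$, with $Y$ compact special. The kernel of the retraction $E(u)\to E$ killing $s$ is free on the conjugates of $s$, which are indexed by $E/C_E(u)$. So the preimage of $E^0$ is
$$
E'=\langle E^0,s_1,\dots,s_p\mid[s_j,C_j]=1\rangle,
$$
where $C_j$ is the centraliser in $E^0$ of a conjugate of $u$. By uniqueness of roots, $C_j$ is the centraliser of an element $u_j\in E^0$.

Each $C_j$ is represented by a local isometry $Z_j\to Y$ with $Z_j$ compact. This is known, see \cite{Fio}, and we recall the reason. We have $E^0\le\HH$ for a finitely generated partially commutative group $\HH$, and $\widetilde Y$ is a convex subcomplex of the corresponding universal cover. By (\ref{eq:far}), the line defined by a cyclically reduced irreducible element is at finite Hausdorff distance from its convex hull. By (\ref{eq:cent}), $C_\HH(u_j)$ therefore acts cocompactly on a convex subcomplex $Z'$. Replace $Z'$ by a cubical neighbourhood meeting $\widetilde Y$. Two vertices of $Z'\cap\widetilde Y$ in the same orbit of $E^0$ and of $C_\HH(u_j)$ are in the same orbit of $C_j$. So we may take $Z_j=C_j\backslash(Z'\cap\widetilde Y)$.

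The group $E'$ is the fundamental group of the complex $Y'$ obtained by attaching each $Z_j\times S^1$ to $Y$ along $Z_j\times\{\ast\}$. Pull back the cover of Theorem \ref{thm:She} along the retraction $Y'\to Y$. The result $\widehat Y'$ is $\widehat Y$ with a copy of $\widehat Z\times S^1$ attached along each elevation $\widehat Z$.

To the partially commutative group of $\widehat Y$, add a generator for each $\widehat Z$, commuting exactly with the hyperplanes which meet $\widehat Z$. The local isometry from $\widehat Y$ extends to a map from $\widehat Y'$ to the standard complex of the enlarged group, and this map is injective on links. Suppose that some edges of $\widehat Y$ at a vertex of $\widehat Z$ have images spanning a cube together with the new generator. Since there is no inter-osculation, these edges lie in $\widehat Z$. They span a cube of $\widehat Z$ by local convexity, and its product with the circle provides the required cube. So the map is a local isometry, and $\widehat Y'$ is special.
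\end{proof}

\begin{cor}\label{cor:univ}
Suppose that $H$ virtually embeds in a finitely generated partially commutative group. Then so does every finitely generated group $G$ which is residually $H$ or satisfies the universal theory of $H$.
\end{cor}
\begin{proof}
The group $H$ is linear, hence equationally Noetherian, so the second hypothesis implies the first. Let $H^0\le\GG$ be normal of finite index in $H$. The intersection of the kernels of all homomorphisms $G\to H/H^0$ has finite index in $G$ and is residually $\GG$. Apply Theorems \ref{thm:embed} and \ref{thm:special}.
\end{proof}

\section{Partially commutative groups of bounded dimension}\label{sec:dim}

In this section we solve Problem 1 of \cite{CK15} in each fixed dimension. We begin with an accessibility lemma in the tradition of Linnell, \cite{Lin}, Weidmann, \cite{Wei}, and Hill, \cite{Hill}. Ramsey's theorem has been used to count hyperplanes, for finitely presented groups, by Beeker and Lazarovich, \cite{BL}.

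For a group acting on a tree, call a subgroup \emph{closed} if it is the pointwise stabiliser of a subtree containing an edge.

\begin{lem}\label{lem:acc}
Let a $k$-generated group $H$ act without inversions on a tree $T$. Suppose that $T$ is the convex hull of an orbit $Hx$, that all vertices outside $Hx$ have valence at least three, and that chains of closed subgroups have at most $M$ terms. Then $T$ has at most $(k+1)3^{M+1}$ orbits of edges.
\end{lem}
\begin{proof}
We may assume that $T$ has an edge and that the action is faithful, so that the trivial group is closed. If $B\le H$ fixes an edge, let $\widehat B$ be the pointwise stabiliser of $\Fix(B)$, and put $w(B)=3^{-j}$, where $j$ is the largest number of terms in a chain of closed subgroups of $\widehat B$. Otherwise, put $w(B)=0$. Then
\begin{equation}\label{eq:weight}
w(B)\le w(C)/3\quad\text{whenever $C$ is closed and $C\lneq B$.}
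\end{equation}
Consider connected cocompact $H$-graphs $S$ with closed edge stabilisers, together with an equivariant surjection $f:S\to T$ taking edges to edges. Summing over orbits of edges and vertices, put
$$
\chi(S)=\sum_ew(H_e)-\sum_yw(H_y).
$$
A suitably subdivided Cayley graph is an example with $\chi=(k-1)w(1)\le k$. We describe two folds which do not increase $\chi$.

\emph{First fold.} Let $e$ have endpoints $y,z$ and stabiliser $C$, and suppose that some $g\in H_y\setminus C$ fixes $f(e)$. Put $C'=\widehat{\langle C,g\rangle}$, and equivariantly identify $e$ with its translates under $C'$. The stabiliser of $e$ becomes $C'$. If $H_z\ne C$, then by (\ref{eq:weight}) the first sum decreases by at least $\frac23w(C)$, and the second by at most $w(H_y)+w(H_z)\le\frac23w(C)$. If $H_z=C$, then $y$ and $z$ are in different orbits, since their weights differ. Now $H_z$ becomes $C'$, while $w(H_y)$ is unchanged because $\Fix(H_y)\subseteq\Fix(C')$. So $\chi$ is unchanged.

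\emph{Second fold.} Suppose that no first fold is possible, but two edges $e\ne e'$ at a vertex $y$ have the same image. Then they are in different orbits and both have stabiliser $C=H_y\cap H_{f(e)}$. Identify them equivariantly. The first sum decreases by $w(C)$. Let $z,z'$ be their other endpoints. If these are in the same orbit, the second sum decreases by at most $w(H_z)\le w(C)$. Otherwise, it decreases by $w(H_z)+w(H_{z'})-w(\langle H_z,H_{z'}\rangle)$. This equals $w(C)$ if one of the two groups is $C$, and is at most $\frac23w(C)$ if neither is.

The first fold enlarges a closed edge stabiliser and the second removes an orbit of edges, so the process stops. Then $f$ is locally injective, hence an isomorphism, and $\chi(T)\le k$.

At a vertex $y\notin Hx$, either the quotient graph has valence at least three, or some incident edge group is a proper subgroup of $H_y$. In both cases, $w(H_y)$ is at most a third of the sum of $w(H_e)$ over the ends of edges at $y$ in the quotient. Hence $k\ge\frac13\sum_ew(H_e)-1$. Since $w(H_e)\ge3^{-M}$, the bound follows.
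\end{proof}

Let $H\le\GG$ be finitely generated, and view it as a set of vertices of $\widetilde X$. A \emph{wall} is a non-trivial partition of $H$ induced by a hyperplane. Finitely many hyperplanes induce a given wall. Their stabilisers are closed under roots, so an element of $H$ preserving the wall preserves each of them, and each side. We may therefore orient the walls $H$-invariantly. There are finitely many orbits of walls, since each orbit contains a wall separating $1$ from a generator.

Two walls \emph{cross} if all four intersections of their sides are non-empty. In that case, any hyperplanes inducing them cross and have adjacent labels. Let $\Gamma_H$ be the graph whose vertices are the orbits of walls, two being adjacent if they contain crossing walls. It has no loops, and its cliques have size at most $\dim\GG$.

\begin{lem}\label{lem:walls}\
\begin{enumerate}
\item The group $H$ embeds in $\GG(\Gamma_H)$.
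\item A chain of subgroups $H\cap P$, with $P$ parabolic in $\GG$, has at most $|\Gamma_H|+1$ terms.
\end{enumerate}
\end{lem}
\begin{proof}
For $x,y\in H$, order the walls separating $x$ from $y$ by inclusion of their sides containing $x$. Let $\psi(x,y)$ be the product of their orbits along a linear extension, with signs given by the orientations. It is well defined, because incomparable walls cross. Given $x,y,z$, let $p_x$ be the similar product over the walls separating $x$ from both $y$ and $z$, and define $p_y$ and $p_z$ likewise. Then $\psi(x,y)=p_xp_y^{-1}$, and similarly for the other pairs. So $\psi(x,y)\psi(y,z)=\psi(x,z)$, and $h\mapsto\psi(1,h)$ is a homomorphism.

For $h\ne1$, the word $\psi(1,h)$ is non-empty, and we claim that it is reduced. If not, it involves walls $W<W'=gW$ with opposite signs, such that the orbit of every wall strictly between them is adjacent to that of $W$. Among the hyperplanes inducing $W$, choose $\h$ whose side containing $h$ is minimal. Since the signs are opposite, $g\h$ has minimal side containing $1$ among the hyperplanes inducing $W'$.

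The hyperplanes $\h$ and $g\h$ correspond to mutually inverse letters in a reduced word for $h$ in $\GG$. So they are separated by a hyperplane whose label is not adjacent to theirs. By minimality, its wall is strictly between $W$ and $W'$. But then the two labels are adjacent, a contradiction. This proves (1).

For an orbit $\omega$ of walls, let $|h|_\omega$ count the walls in $\omega$ separating $1$ from $h$. Each function $|\cdot|_v$ on $H$ is a non-negative linear combination of the functions $|\cdot|_\omega$. For $C\le H$, we have $v\in\supp(C)$ if and only if $|\cdot|_v$ is unbounded on $C$. So $\supp(C)$ is determined by the set of $\omega$ for which $|\cdot|_\omega$ is unbounded on $C$. The subgroups in (2) satisfy $C=H\cap\Pc(C)$, so their supports increase strictly along a chain. Hence so do these sets of orbits.
\end{proof}

\begin{thm}\label{thm:dim}
For all $k$ and $d$ there is $N(k,d)$ such that every $k$-generated subgroup $H$ of a partially commutative group $\GG$ of dimension at most $d$ embeds in a partially commutative group with at most $N(k,d)$ generators.
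\end{thm}
\begin{proof}
We may assume that $\GG$ is finitely generated. By Lemma \ref{lem:walls}(1), it suffices to find a bound $|\Gamma_H|\le N(k,d)$. We use induction on $d$, starting from $N(k,0)=0$. By Ramsey's theorem, it is enough to bound the size of a set of pairwise non-adjacent vertices of $\Gamma_H$.

The walls in such a set of orbits do not cross, so they are dual to the edges of a tree $T$ on which $H$ acts without inversions. The set $H$ maps onto an orbit $Hx$ of vertices. Distinct edges induce distinct non-trivial partitions of $Hx$. So $T$ is the convex hull of $Hx$, and all other vertices have valence at least three. Edge stabilisers are intersections of $H$ with hyperplane stabilisers, so closed subgroups are intersections of $H$ with parabolic subgroups.

Let $C_1<\dots<C_m$ be a strict chain of closed subgroups, and put $P_i=\Pc(C_i)$. All $P_i$ lie in one hyperplane stabiliser $Q$, which is a partially commutative group of dimension at most $d-1$. Let $\rho:\GG\to Q$ be a retraction. Then $C_i=H\cap(\rho(H)\cap P_i)$, so the subgroups $\rho(H)\cap P_i$ form a strict chain. Applying Lemma \ref{lem:walls}(2) and the induction hypothesis to $\rho(H)\le Q$ gives $m\le N(k,d-1)+1$. Now Lemma \ref{lem:acc} bounds the number of orbits of edges of $T$.
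\end{proof}

\section{Groups acting on real cubings}\label{sec:main}

We use two facts from \cite{CK15}. A non-trivial finitely generated group acts essentially freely and co-specially on a real cubing if and only if it is a limit group over a finitely generated partially commutative group. Every subgroup of a finitely generated partially commutative group acts freely and co-specially on a cubing of finite width.

\begin{thm}\label{thm:main}
For a non-trivial finitely generated group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ acts essentially freely and co-specially on a real cubing;
\item for some $d$, the group $G$ is residually a partially commutative group of dimension at most $d$;
\item $G$ embeds in an iterated centraliser extension over a finitely generated partially commutative group.
\end{enumerate}
If they hold, then $G$ is a subgroup of a virtually compact special group, and a finite index subgroup of $G$ acts freely and co-specially on a cubing of finite width.
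\end{thm}
\begin{proof}
The first fact gives (1)$\Rightarrow$(2) and, with Proposition \ref{prop:comp}, (3)$\Rightarrow$(1). Assume (2) and let $G$ be $k$-generated. By Theorem \ref{thm:dim}, $G$ is residually $\GG$, where $\GG$ is the free product of the finitely many partially commutative groups with at most $N(k,d)$ generators. By Theorem \ref{thm:embed}, $G$ embeds in a product of $r$ limit groups over $\GG$, for some $r$. So it is a limit group over $\GG^r$, and a second application of Theorem \ref{thm:embed} gives (3). The last assertion follows from Theorem \ref{thm:special} and the second fact.
\end{proof}

We finish by showing that the theorem is sharp in two respects. The first example is related to the theorem of Crisp and Wiest, \cite{CW}, that the group $\langle x,y,z\mid x^2y^2z^2\rangle$ embeds in no partially commutative group.

\begin{prop}
Let $G_m=\langle a,b,t\mid[t,a^{2m}b^{2m}]=1\rangle$, a limit group over $F(a,b)$. Then $G_1$ embeds in no partially commutative group. Neither does any subgroup of index at most $n$ in $G_{n!}$.
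\end{prop}
\begin{proof}
A subgroup of index at most $n$ in $G_m$, $m=n!$, contains $\langle a^m,b^m,t^m\rangle\cong G_1$. So it suffices to treat $G_1$. Suppose that $G_1\le\GG$, and put $u=a^2b^2$, $c=ab$ and $c'=aca^{-1}$, so that $u=c'c$. We first show that $c\in\Pc(u)$.

Let $v\notin\supp(u)$, and suppose that $c$ is hyperbolic in $T_v$, with axis $\gamma$ and translation length $l$. Since $c'c$ is elliptic, the axes $\gamma$ and $a\gamma$ share a segment $I$ of length $l$, on which $c$ and $c'$ translate in opposite directions. Choose $j$ so that $J=c^{-j}a^{-1}I\subseteq\gamma$ shares an edge with $I$. The element $ac^j$ maps $J$ onto $I$, reversing the orientation of $\gamma$, so it reverses the segment $I\cap J$. Its square fixes the endpoints of this segment, while it does not. This is impossible, since vertex stabilisers are closed under roots.

Thus $c$, $c'$ and $c'c$ are elliptic in $T_v$. By (\ref{eq:serre}), $\supp(\{c,c'\})=\supp(u)$, and so $c\in\Pc(u)$.

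By (\ref{eq:cent}), the subgroup $H=\langle c,u,t\rangle$ lies in $P_0\times P_1\times\dots\times P_r$, where $\Pc(u)=P_1\times\dots\times P_r$. The projection to $P_0$ kills $u$, and every other projection has cyclic image on $\langle u,t\rangle\cong\BZ^2$. So each of these projections has non-trivial kernel on $H$. On the other hand, $c$ and $u$ generate a free group of rank two, so $H=\langle c,u\rangle\ast_{\langle u\rangle}\langle u,t\rangle\cong\BZ\ast\BZ^2$. In this group, finitely many non-trivial normal subgroups have non-trivial intersection, a contradiction.
\end{proof}

\begin{prop}
There is a $5$-generated group which is fully residually partially commutative, but is not linear. In particular, the bound $d$ cannot be removed from Theorem \ref{thm:main}.
\end{prop}
\begin{proof}
For $r\ge0$, let $\GG_r$ have generators $x_0,\dots,x_{r+1},p,p'$, where $x_i$ and $x_j$ commute when $|i-j|\ge2$, and $p,p'$ commute with $x_0,\dots,x_r$. Define $\varphi_r:F=F(a,b,y_1,y_2,y_3)\to\GG_r$ by
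$$
a\mapsto x_1\cdots x_{r+1},\quad b\mapsto x_0,\quad y_1\mapsto p,\quad y_2\mapsto p',\quad y_3\mapsto p^r.
$$
The group $G=F/\bigcap_r\ker\varphi_r$ is discriminated by the products $\GG_0\times\dots\times\GG_r$.

Put $b_i=a^iba^{-i}$. By induction and Britton's lemma, $\varphi_r(b_i)$ lies in $\langle x_0,\dots,x_i\rangle\setminus\langle x_0,\dots,x_{i-1}\rangle$ for $0\le i\le r+1$. Choose $t_r\in\langle y_1,y_2,y_3\rangle$ which is killed by $\varphi_0,\dots,\varphi_{r-1}$ but not by $\varphi_r$; a suitable iterated commutator of conjugates of the elements $y_3y_1^{-j}$, $j<r$, will do. Then $[t_r,b_i]=1$ in $G$ for $0\le i\le r$, while $\varphi_r([t_r,b_{r+1}])\ne1$ by (\ref{eq:cent}). So the system $\{[z,x^iyx^{-i}]=1\}_{i\ge0}$ is not equivalent over $G$ to a finite subsystem, and $G$ is not linear.
\end{proof}

\end{document}
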